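\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Gam}{\widehat{\Gamma}}
\newcommand{\vir}{\mathrm{vir}}
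\newcommand{\git}{\mathord{/\mkern-6mu/}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Hodge-theoretic mirror symmetry for Calabi--Yau GIT quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Calabi--Yau manifold cut out of a GIT quotient $V\git G$ by a section of a representation $E$ with $\det E\simeq\det V$. The group may be nonabelian and $E$ need not be convex. We prove that the A-model variation of Hodge structure of $X$, taken on a subspace of cohomology containing all tautological classes and with the rational structure defined by the Gamma class, is a direct summand of the cohomology of an explicit family of hypersurfaces. In particular it extends over a quasi-projective base, and all central charges are ratios of periods. As an application, $X$ contains a rational curve if one of its odd Chern classes is rationally nonzero.
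\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The genus zero Gromov--Witten invariants of a Calabi--Yau manifold $X$ define a formal variation of Hodge structure near the large radius limit, called the \textit{A-model}. Mirror symmetry predicts that the A-model comes from a family of algebraic varieties \cite{Mor}, and that the Betti rational structure of this family is given by the Gamma class of $X$ \cite{Hos, Iri09, KKP}. When $X$ is a zero locus in a GIT quotient, Webb \cite{Web} gave an explicit formula for a small $I$-function of $X$, with no assumption that the group is abelian or that the bundle is convex. That formula is an identity of formal series. It does not provide a mirror family, a rational structure, or a continuation away from the large radius limit.

Our goal is to provide these in the nonabelian and nonconvex setting (Theorem \ref{thm:main}). We compare both $X$ and its mirror with a noncompact toric orbifold $\cE$, whose periods are Gamma series with values in $H^*_c(\cE)$. The equations of $X$ define a map $H^*_c(\cE)\to H^*(X)$, and the decomposition theorem shows that the resulting map on periods factors through a pure Hodge structure (Section \ref{sec:kappa}). Quasimaps with a base point at an orbifold point show that it respects Hodge filtrations (Section \ref{sec:qmaps}). Finally, a Mumford--Tate argument turns this local morphism into a global one.

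\subsection{Setup and main theorems}\label{sec:setup}
Let $G$ be a connected complex reductive group with maximal torus $T$ of rank $k$, Weyl group $W$, and $m$ positive roots. Write $M=\chi(T)$ and $\Lambda=\Hom(M,\ZZ)$. Let $V$ and $E$ be representations of $G$ with weights $\xi_1,\dots,\xi_n$ and $\epsilon_1,\dots,\epsilon_r$, and let
\[
(a_1,\dots,a_N)=(\xi_1,\dots,\xi_n,-\epsilon_1,\dots,-\epsilon_r)
\]
be the weights of $V\oplus E^\vee$. Fix an equivariant polynomial map $s:V\to E$ with zero scheme $Y$, and a character $\theta\in\chi(G)$ with semistable loci $V^{ss}$ and $Y^{ss}$. We assume:
\begin{enumerate}
\item $\CC[V]^T=\CC$, and $\theta$ is not a nonnegative combination of fewer than $k$ of the $a_i$.
\item $s$ is transverse to zero on $V^{ss}$, the group $G$ acts freely on $Y^{ss}$, and $X:=Y^{ss}/G$ is connected of dimension $D\geq1$.
\item $\det V\simeq\det E$; that is, $\sum a_i=0$.
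\item Either
\begin{enumerate}
\item $s$ is regular, meaning that $Y$ has codimension $r$ in $V$, or
\item $G$ acts freely on $V^{ss}$, and the values of equivariant polynomial maps $V\to E$ span $E$ at each point of $V^{ss}$.
\end{enumerate}
\end{enumerate}
Then $X$ is a projective manifold with trivial canonical bundle. Assumption (4) is used only to quote a quasimap wall-crossing theorem.

\begin{example}
Take the standard presentation of a product of Grassmannians or type A flag varieties, and let $E$ be any polynomial functor in the duals of the tautological subbundles. Then (1) and (4b) hold, and (3) is the adjunction condition for a Calabi--Yau zero locus. If instead $G$ is a torus and $\theta$ is generic, case (4a) allows toric complete intersections for which neither the defining line bundles nor the ambient anticanonical bundle is nef.
\end{example}

\subsubsection{The A-model}
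Let $\deg$ act on $H^{2j}$ by $j$. Write $H^{\leq j}$ for the even classes with $\deg\leq j$, and put $\Theta=(2\pi\ii)^{\deg}$ and $x^\vee=(-1)^{\deg}x$. For $\tau\in H^2(X,\CC)$ define the formal operator
\begin{equation}\label{eq:S}
\cS_\tau x=e^{\tau}\bigg(x+\sum_{\beta\neq0}e^{\pair{\tau}{\beta}}(ev_2)_*\Big(\frac{ev_1^*x}{1-\psi_2}\cap[\overline{M}_{0,2}(X,\beta)]^{\vir}\Big)\bigg),
\end{equation}
which trivializes the quantum connection. In this trivialization the A-model is the constant local system $H^{ev}(X,\CC)$ with Hodge filtration, rational structure, and pairing
\begin{equation}\label{eq:A}
F^p_\tau=\cS_\tau H^{\leq D-p},\qquad (2\pi\ii)^{-D}\,\Gam_X\,\Theta H^{ev}(X,\QQ),\qquad Q(x,y)=(2\pi\ii)^D\int_Xx^\vee y.
\end{equation}
Here $\Gam_X$ is the product of $\Gamma(1+x)$ over the Chern roots $x$ of $X$. By Riemann--Roch, $Q$ restricts to the Euler pairing on the rational structure. Set $J(\tau)=\cS_\tau1$. The \textit{central charge} of $\mathcal F\in K^0(X)$ is
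\[
\mathsf Z_{\mathcal F}(\tau)=(2\pi\ii)^{-D}\int_XJ(\tau)^\vee\,\Gam_X\,\Theta(\ch\mathcal F).
\]

\subsubsection{The mirror family}
Put $d=N-k=D+2r+2m$. For $q$ in the dual torus $T^\vee=\Hom(\Lambda,\CC^*)$ define
\[
\TT_q=\Big\{w\in(\CC^*)^N\;\Big|\;\prod_iw_i^{\pair{a_i}{\delta}}=q^\delta\text{ for all }\delta\in\Lambda\Big\}\Big/\CC^*,\qquad Z_q=\Big\{\sum_i w_i=0\Big\}\subset\TT_q.
\]
The variety $\TT_q$ is a torsor under a torus of dimension $d-1$; let $\Omega$ be its standard logarithmic volume form. For general $q$, the closure $\overline Z_q$ in a suitable toric compactification is smooth and projective (Section \ref{sec:hodge}). For $b\in\ZZ^N$ with $|b|:=\sum b_i\geq1$ set
\[
\omega_b=(|b|-1)!\,\frac{w^b}{(\sum w_i)^{|b|}}\,\Omega\;\in\; H^{d-1}(\TT_q\setminus Z_q,\CC).
\]
We write $q=\exp t$ with $t\in M_\CC$, so that each $\chi\in M$ defines a Gauss--Manin derivative $\nabla_\chi$. Let $e_1,\dots,e_N$ be the standard basis of $\ZZ^N$. Following the proposal of Hori and Vafa \cite[App~A]{HV}, put
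\[
\omega=\Big(\prod_{\alpha>0}\nabla_\alpha\Big)\omega_{e_{n+1}+\dots+e_N},\qquad\qquad\sigma=\sum_j\epsilon_j+\sum_{\alpha>0}\alpha,
\]
and restrict the family to the points $\hat q=(-1)^\sigma q$ with $q\in\chi(G)\otimes\CC^*$.

\subsubsection{Results}
In Section \ref{sec:kappa} we define a graded subspace $\sH\subset H^{ev}(X,\QQ)$ spanned by algebraic classes. It contains $1$ and is stable under multiplication by Chern classes of representations of $G$. In Section \ref{sec:prelim} we define a convex \textit{large radius domain} $\cD_G\subset\chi(G)_\CC$, which contains $-y\theta$ for all $y\gg0$.

\begin{theorem}\label{thm:main}
There is a mirror map $\tau(t)=t+\tau'(q)$, where $\tau'$ is a convergent series with coefficients in $\sH\cap H^2(X)$ and no constant term, with the following properties.
\begin{enumerate}
\item[(i)] The operator $\cS_{\tau(t)}$, expanded in $q$, preserves $\sH_\CC$ and converges there for $t\in\cD_G$. The data \eqref{eq:A} restrict to a rational variation of Hodge structure of weight $D$ on $\sH_\CC$.
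\item[(ii)] There is a dense Zariski open set $U\subset\chi(G)\otimes\CC^*$, a connected finite \'etale cover $\widetilde U\to U$, and a direct summand
\[
\bA\subset H^{d-2}(\overline Z_{\hat q},\QQ)(r+m-1)
\]
of rational variations of Hodge structure on $\widetilde U$, whose pullback along a lift $\cD_G\to\widetilde U$ of $\exp$ is isomorphic to the variation in (i). Up to sign, $Q$ extends to a polarization of $\bA$.
\end{enumerate}
\end{theorem}

For instance, if $X$ is a threefold and $\chi(G)$ spans $H^2(X,\QQ)$, then $\sH=H^{ev}(X,\QQ)$ and $\tau$ is a submersion, so the theorem describes the entire A-model.

\begin{corollary}\label{cor:gamma}
For each $\mathcal F\in K^0(X)$ there is a flat family of classes $\gamma_{\mathcal F}\in H_{d-1}(\TT_{\hat q}\setminus Z_{\hat q},\QQ)$ over $\cD_G$ such that
\[
\mathsf Z_{\mathcal F}(\tau(t))=\int_{\gamma_{\mathcal F}}\omega\;\Big/\int_{\gamma_{\mathcal O_{pt}}}\omega.
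\]
\end{corollary}

\begin{corollary}\label{cor:curves}
If some odd Chern class of $X$ is nonzero in $H^*(X,\QQ)$, then $X$ has a nonzero genus zero Gromov--Witten invariant of nonzero degree, and hence contains a rational curve. For threefolds this applies whenever the Euler characteristic is nonzero.
\end{corollary}

\begin{remark}
The closest earlier result is due to Iritani \cite{Iri11}, building on Givental's mirror theorem \cite{Giv}. He identified central charges with periods for nef toric complete intersections, and proved an isomorphism of integral variations for the ambient part of Batyrev's hypersurfaces. For complete intersections in flag varieties, mirrors were proposed in \cite{BCKS}, the Hori--Vafa formula for $J$-functions of Grassmannians was proved in \cite{BCK}, and Landau--Ginzburg mirrors of Grassmannians and minuscule flag varieties were established in \cite{MR, LT}. Nonconvex $I$-functions were found in \cite{Wan, Web}. We know of no earlier general result like Theorem \ref{thm:main} for nonabelian groups or for nonconvex bundles.
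\end{remark}

\begin{remark}
The varieties $\overline Z_{\hat q}$ usually have dimension larger than $D$; we do not construct a mirror Calabi--Yau manifold of dimension $D$. We work with rational rather than integral structures, and unlike \cite{Web} we do not allow $X$ itself to be an orbifold.
\end{remark}

\subsection{Conventions and notation}
Cohomology has rational coefficients unless the context requires $\CC$. A character and the first Chern class of its line bundle are denoted by the same letter. For $A\subset\{1,\dots,N\}$ we put $e_A=\sum_{i\in A}e_i$, and for $b\in\ZZ^N$ we put $A(b)=\{i\mid b_i>0\}$. Formal series in $q$ have finitely many terms of $\theta$-degree below any given bound.

\section{The mirror family and its periods}
This section concerns only the torus $T$ and the weights $a_i$. Its results are essentially known: see Batyrev \cite{Bat} for the Hodge theory, Borisov--Horja \cite{BH} for the Gamma series, and Han \cite{Han} for their comparison with periods. We give proofs in the form we need, in which the vectors $v_i$ below may repeat.

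\subsection{Preliminaries}\label{sec:prelim}
By (1) some $\zeta\in\Lambda$ is positive on every $\xi_i$. By (2) no component of $s$ is constant, so $\zeta$ is also positive on every $\epsilon_j$. In particular no $a_i$ is zero.

Since $T$ acts freely at some point of $V$, the $a_i$ generate $M$. Hence $\delta\mapsto(\pair{a_i}{\delta})_i$ identifies $\Lambda$ with a saturated sublattice of $\ZZ^N$, on which $|\cdot|$ vanishes by (3). The images $v_i$ of the $e_i$ in $\ZZ^N/\Lambda$ span a cone $C$ over a polytope $\Delta$ of dimension $d-1$. Call $b\in\ZZ^N$ \textit{interior} if its image lies in the interior of $C$; equivalently,
\begin{equation}\label{eq:interior}
b_i+\pair{a_i}{\lambda}>0\text{ for all }i,\qquad\text{for some }\lambda\in\Lambda_\QQ.
\end{equation}
If $b$ is interior then so is $b+e_i$. A vector $b\geq0$ is interior if and only if the $a_i$ with $i\notin A(b)$ lie in an open half-space. In particular, if $b$ is interior then so is $e_{A(b)}$.

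A \textit{wall} is a cone spanned by fewer than $k$ of the $a_i$. Let $\mathfrak c\subset M_\RR$ be the component of the complement of the walls that contains $\theta$. Any cone spanned by some of the $a_i$ that contains $\theta$ has $\mathfrak c$ in its interior. Choose independent $\eta_1,\dots,\eta_k\in M$ spanning a cone that lies in $\mathfrak c\cup\{0\}$ and has $\theta$ in its interior. Define
\[
\cD=\Big\{\sum t_j\eta_j\;\Big|\;\re t_j<-L\Big\}\subset M_\CC,\qquad\cD_G=\cD\cap\chi(G)_\CC,
\]
where the constant $L$ will be enlarged finitely many times.

Call $q$ \textit{nondegenerate} if for each nonzero face $C'$ of $C$ the equation $\sum_{v_i\in C'}w_iv_i=0$ has no solution on $\TT_q$.

\begin{lemma}\label{lem:nondeg}
If $L$ is large, then $\exp t$ is nondegenerate for all $t\in\cD$.
\end{lemma}
\begin{proof}
Choose $c>0$ so that, for every relation $\sum u_iv_i=0$ with $\max|u_i|=1$, the family $(v_i)_{|u_i|\geq e^{-c}}$ is linearly dependent. Suppose $w$ solves the equation for $C'$. A supporting functional of $C'$ gives a one-parameter subgroup that preserves $\TT_q$, fixes the $w_i$ with $v_i\in C'$, and shrinks the others. So we may assume that $\max|w_i|=1$ and that the maximum is attained with $v_i\in C'$.

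Put $h_i=-\log|w_i|\geq0$, so that $-\re t=\sum h_ia_i$. The family $(v_i)_{h_i\leq c}$ is dependent, which means that some nonzero $\delta\in\Lambda$ kills all $a_i$ with $h_i>c$. Thus $-\re t$ lies within a bounded distance of a wall. This is impossible for large $L$.
\end{proof}

\subsection{Hodge theory}\label{sec:hodge}
Let $P\supset\TT_q$ be the smooth projective toric variety of a fixed fan refining the normal fan of $\Delta$, with boundary $\partial$. Nondegeneracy is a Zariski open condition, and it implies that $\overline Z_q\subset P$ is smooth, nef, big, and transverse to the strata of $\partial$. Over the nondegenerate locus we have local systems
\[
\LL_q=H^{d-1}(P\setminus\overline Z_q,\partial\setminus\overline Z_q),\qquad\VV_q=\mathrm{image}\big(\LL_q\to H^{d-1}(\TT_q\setminus Z_q)\big).
\]
The forms $\omega_b$ with $b$ interior and $|b|=j$ span $H^0(P,K_P(j\overline Z_q))$, so they define algebraic sections of $\LL\otimes\mathcal O$. Taking the Lie derivative along $w_i\partial/\partial w_i$ gives the first of the relations
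\begin{equation}\label{eq:omega}
\nabla_{a_i}\omega_b=b_i\omega_b-\omega_{b+e_i},\qquad\qquad\omega_{b+\delta}=q^\delta\omega_b\quad(\delta\in\Lambda),
\end{equation}
and the second is the definition of $\TT_q$.

\begin{lemma}\label{lem:hodge}
The variation $\VV$ is pure of weight $d$ and is isomorphic to a direct summand of $H^{d-2}(\overline Z_q)(-1)$. The subspace $F^p\VV_q$ is spanned by the $\omega_b$ with $b$ interior and $|b|\leq d-p$, and likewise for $\LL_q$.
\end{lemma}
\begin{proof}
The map defining $\VV_q$ factors through the middle term of the exact sequence
\[
H^{d-1}(P)\to H^{d-1}(P\setminus\overline Z_q)\to H^{d-2}(\overline Z_q)(-1),
\]
and $H^{d-1}(P)$ restricts to zero on $\TT_q$. So $\VV$ is a subquotient, hence a summand, of the polarizable variation on the right.

The complex $\Omega_P^\bullet(\log\partial)(-\partial)(*\overline Z_q)$ computes $\LL_q$. Since $\overline Z_q$ is smooth and transverse to $\partial$, the Hodge filtration is induced by the order of pole \cite[II.3.13]{Del70}. That is, $F^p$ comes from the subcomplex with terms $\Omega^j_P(\log\partial)(-\partial)((j-p+1)\overline Z_q)$ for $j\geq p$. Each term is a sum of copies of $K_P((j-p+1)\overline Z_q)$, which has no higher cohomology by Kawamata--Viehweg vanishing. Hence $F^p\LL_q$ is the image of $H^0(P,K_P((d-p)\overline Z_q))$ for $p\leq d-1$. The statement for $\VV_q$ follows by strictness.
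\end{proof}

\subsection{Gamma series}
Let $\cE=(V\oplus E^\vee)\git_\theta T$, a toric orbifold of dimension $d$ whose coarse space is projective over the affine quotient $\cE_0$. Let $\cE_A$ be the locus where the coordinates indexed by $A$ vanish. It is nonempty exactly when $\theta$ lies in the cone spanned by the $a_i$ with $i\notin A$, and in that case it is compact exactly when $e_A$ is interior. The orbifold $\cE$ retracts onto the fiber $\cE_{core}$ over the vertex $o\in\cE_0$, the ring $H^*(\cE)$ is generated by $M$, and the Poincar\'e dual space $H^*_c(\cE)$ is spanned by the classes of the compact $\cE_A$ (see \cite[Sec~2--3]{HS}).

For $j\in\ZZ$ put $R_j(x)=\Gamma(1+x)/\Gamma(1+x+j)$. Put $R^\circ_j=R_j$ if $j\geq0$ and $R_j^\circ=R_j/x$ if $j<0$. Define
\[
c_b=(-1)^{|b|}\prod_iR_{-b_i}(a_i)\in H^*(\cE),\qquad c^\circ_b=(-1)^{|b|}[\cE_{A(b)}]\prod_iR^\circ_{-b_i}(a_i)\in H^*_c(\cE),
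\]
the second for interior $b$ only. The map $H_c^*(\cE)\to H^*(\cE)$ sends $c_b^\circ$ to $c_b$. Both families satisfy
\begin{equation}\label{eq:rec}
c_{b+e_i}=(b_i-a_i)c_b,
\end{equation}
because $R_{j-1}=(x+j)R_j$ and $a_i[\cE_A]=[\cE_{A\cup\{i\}}]$ for $i\notin A$. Regarding $t$ as a cohomology class, set
\[
\Psi_b(t)=e^t\sum_{\delta\in\Lambda}q^\delta c_{b-\delta},\qquad\qquad\Psi^\circ_b(t)=e^t\sum_{\delta\in\Lambda}q^\delta c^\circ_{b-\delta}.
\]

\begin{lemma}\label{lem:series}
For large $L$ the following hold.
\begin{enumerate}
\item[(i)] All $\Psi_b$ and $\Psi_b^\circ$ converge on $\cD$ and satisfy the relations \eqref{eq:omega}.
\item[(ii)] If $b\geq0$, each nonzero term with $\delta\neq0$ has $\pair{\eta}{\delta}>0$ for all $\eta\in\mathfrak c$.
\item[(iii)] For $t\in\cD$, the rule $\omega_b\mapsto\Psi_b(t)$ defines a linear map $H^{d-1}(\TT_q\setminus Z_q,\CC)\to H^*(\cE,\CC)$.
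\end{enumerate}
\end{lemma}
\begin{proof}
Suppose the term indexed by $\delta$ is nonzero and let $A=A(b-\delta)$. Then $\cE_A$ is nonempty, so the $a_i$ with $i\notin A$ span $M_\RR$, and each $\eta\in\mathfrak c$ is a combination of them with positive coefficients. Moreover $\pair{a_i}{\delta}\geq b_i$ for $i\notin A$. This proves (ii), and it bounds each $\pair{\eta_j}{\delta}$ from below in terms of $b$. Since $\sum\pair{a_i}{\delta}=0$, Stirling's formula shows that the coefficients grow at most exponentially in $\delta$, at a rate independent of $b$. Convergence follows. The relations follow from \eqref{eq:rec}.

The regular top forms on the affine variety $\TT_q\setminus Z_q$ are spanned by the $\omega_b$, subject only to $\omega_{b+\delta}=q^\delta\omega_b$ and $|b|\omega_b=\sum_i\omega_{b+e_i}$. The exact forms are spanned by Lie derivatives along invariant vector fields, namely by $\sum u_i(b_i\omega_b-\omega_{b+e_i})$ with $\sum u_ia_i=0$. The $\Psi_b$ satisfy all these relations by (i), which proves (iii).
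\end{proof}

\subsection{Rational cycles}
Put $\Gam_\cE=\prod_i\Gamma(1+a_i)$. We will use twice that
\begin{equation}\label{eq:reflect}
\Gamma(1+x)\Gamma(1-x)=\frac{\pi x}{\sin\pi x}\quad\text{is an invertible power series in }2\pi\ii x\text{ over }\QQ.
\end{equation}

\begin{proposition}\label{prop:periods}
For each $u\in H^*(\cE,\QQ)$ there is a flat section $\gamma$ of $\LL_\QQ^\vee$ over $\cD$ such that
\[
\int_\gamma\omega_b=\int_\cE\Theta(u)\,\Gam_\cE^{-1}\,\Psi_b^\circ\qquad\text{for all interior }b.
\]
\end{proposition}
\begin{proof}
As in \cite{AGIS, Han}, we start from the positive real locus. For real $t$ its closure in $P$ is a relative cycle disjoint from $\overline Z_q$. Extend it to a flat section $\gamma^+$ over $\cD$ and let $\Pi_b=\int_{\gamma^+}\omega_b$.

The domain $\cD$ is the universal cover of a punctured polydisc. The Gauss--Manin connection is regular with quasi-unipotent monodromy, so there are convergent expansions
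\[
\Pi_b(t)=\sum_{\delta\in\Lambda_\QQ}q^\delta\,\Pi_{b,\delta}(t)
\]
in which the $\Pi_{b,\delta}$ are polynomials of bounded degree, the $\delta$ have bounded denominators, and the $\pair{\eta_j}{\delta}$ are bounded below. Let $\gamma^u$ be the component of $\gamma^+$ on which the translations by $2\pi\ii M$ act unipotently. It is rational, and its periods are the subsums over $\delta\in\Lambda$. We claim that
\begin{equation}\label{eq:unip}
\int_{\gamma^u}\omega_b=(-1)^d\int_\cE\Gam_\cE^\vee\,\Psi_b^\circ.
\end{equation}
Translation by $2\pi\ii\chi$ multiplies $\Psi_b^\circ$ by $\Theta(e^\chi)$, and the classes $e^\chi$ span $H^*(\cE,\QQ)$. So the proposition follows from \eqref{eq:unip} and \eqref{eq:reflect}.

By \eqref{eq:omega} we have $\Pi_{b,\delta}=\Pi_{b-\delta,0}$ for $\delta\in\Lambda$, and $\Pi_{b+e_i,0}=(b_i-\partial_{a_i})\Pi_{b,0}$. The right side of \eqref{eq:unip} satisfies the same relations, and $b_i-\partial_{a_i}$ is invertible on polynomials when $b_i\neq0$. We may therefore raise the negative entries of $b$ to $0$ and then lower the positive entries to $1$, staying among interior vectors. It remains to show that for interior $e_A$,
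\begin{equation}\label{eq:leading}
\Pi_{e_A,0}(-\eta)=\int_{\cE_A}e^{\eta}\,\Gam_\cE.
\end{equation}

For real $\eta$, the period $\Pi_{e_A}(-\eta)$ is the integral of $w^{e_A}\exp(-\sum w_i)$, with $w_i=e^{-h_i}$, over the affine space $\{h\in\RR^N\mid\sum h_ia_i=\eta\}$. The function $\varphi_0(h)=e^{-h}\exp(-e^{-h})$ is a probability density with distribution function $\exp(-e^{-h})$. It follows that
\[
\Pi_{e_A}(-\eta)=(\varphi*\mathrm{DH}_A)(\eta),
\]
where $\varphi$ and $\mathrm{DH}_A$ are the pushforwards under $h\mapsto\sum h_ia_i$ of $\prod_i\varphi_0(h_i)$ and of Lebesgue measure on $\{h\geq0\mid h_i=0\text{ for }i\in A\}$, respectively.

The function $\varphi$ decays exponentially. The measure $\mathrm{DH}_A$ is homogeneous, and it is locally finite because $e_A$ is interior. By the Duistermaat--Heckman theorem \cite{DH} its density on $\mathfrak c$ is the polynomial $\int_{\cE_A}e^\eta$. Replacing $\mathrm{DH}_A$ by this polynomial on all of $M_\RR$ therefore changes the convolution by an amount that tends to $0$ along every ray in $\mathfrak c$. Since $\int e^{-hx}\varphi_0(h)\,dh=\Gamma(1+x)$, we get
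\[
\Pi_{e_A}(-\eta)-\int_{\cE_A}e^\eta\,\Gam_\cE\longrightarrow0
\]
along these rays. On a general ray in $\cD$ the numbers $\pair{\eta}{\delta}$ are distinct, and the nonzero term for which this number is smallest dominates the expansion. So the term $\delta=0$ of the difference vanishes, which is \eqref{eq:leading}.
\end{proof}

\section{From the toric orbifold to the zero locus}\label{sec:kappa}
We construct a map $\kappa:H^*_c(\cE)\to H^*(X)$ and evaluate it on toric strata. When $G=T$ and $E$ is convex, $\cE$ is the total space of $E^\vee$, and the comparison is the one underlying quantum Serre duality for narrow cohomology \cite{Sho}. In general $\cE$ is larger than this total space.

\subsection{Construction}
The function $g(v,p)=\pair{p}{s(v)}$ on $V\oplus E^\vee$ descends to $\cE_0$ and vanishes at $o$. Let $\mathcal N$ denote the locus $\re g>0$ in any space on which $g$ is defined. In $V^{ss}\times E^\vee$ it is a bundle of half-spaces over $V^{ss}\setminus Y^{ss}$. Since $[(V^{ss}\times E^\vee)/T]$ is open in $\cE$, we may define $\nu$ to be the composition
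\begin{multline*}
H^*_c(\cE)=H^*(\cE,\cE\setminus\cE_{core})\to H^*(\cE,\mathcal N)\to H_T^*(V^{ss}\times E^\vee,\mathcal N)\\
\simeq H^*_T(V^{ss},V^{ss}\setminus Y^{ss})\simeq H_T^{*-2r}(Y^{ss}),
\end{multline*}
where the last map is the Thom isomorphism. The map $\nu$ commutes with multiplication by characters.

For each Borel subgroup $B\supset T$ we have $H^*_T(Y^{ss})=H^*(Y^{ss}/B)$, and hence a pushforward $\pi^B_*$ to $H^*(X)$. Write $\pi_*$ for the one whose relative tangent weights are the positive roots. Comparing orientations of the fibers gives
\begin{equation}\label{eq:borel}
\pi^B_*=(-1)^{\#\{\alpha>0\,\mid\,\alpha\text{ is a root of }B\}}\,\pi_*,\qquad\qquad\pi_*\prod_{\alpha>0}\alpha=|W|.
\end{equation}

\begin{definition}
Set $\kappa=\pi_*\nu$, a map that lowers $\deg$ by $r+m$, and let $\sH=\kappa(H^*_c(\cE,\QQ))$.
\end{definition}

\begin{proposition}\label{prop:radical}
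The map $\nu$ vanishes on the kernel of $H_c^*(\cE)\to H^*(\cE)$.
\end{proposition}
\begin{proof}
Scaling $p$ retracts $\mathcal N$ onto $g^{-1}(1)$. So it suffices to show that in
\[
H^*(\cE,\cE\setminus\cE_{core})\to H^*(\cE,g^{-1}(1))\to H^*(\cE)
\]
the first arrow has the same kernel as the composition. By the decomposition theorem \cite[Thm~6.2.5]{BBD}, the direct image of $\QQ$ on $\cE_0$ is a sum of shifts of simple perverse sheaves $\mathcal P$. The sequence above is then a sum of shifts of sequences
\[
H^*_{\{o\}}(\cE_0,\mathcal P)\to H^*(\cE_0,j_!j^*\mathcal P)\to H^*(\cE_0,\mathcal P),
\]
where $j$ is the inclusion of $\{g\neq1\}$. If $\mathcal P$ is supported at $o$, both arrows are isomorphisms. Otherwise $\mathcal P$ has no subobject supported at $o$, so the left group lives in degrees $>0$. On the other hand $j$ and $\cE_0$ are affine, so $j_!j^*\mathcal P$ is perverse and the middle group lives in degrees $\leq0$ by Artin vanishing \cite[Sec~4.1]{BBD}. Hence in this case the first arrow is zero.
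\end{proof}

\subsection{Classes of strata}
Let $\mu\in\Lambda_\QQ$ be nonzero on every $a_i$, and let $A_\mu=\{i\mid\pair{a_i}{\mu}<0\}$. Then $e_{A_\mu}$ is interior. Let $V^+\subset V$ and $E^+\subset E$ be the sums of the weight spaces on which $\mu$ is positive. Every equivariant polynomial map sends $V^+$ to $E^+$. Thus $Y^{ss}\cap V^+$ carries the localized Euler class of $s:V^{ss}\cap V^+\to E^+$, and we denote its image in $H^*_T(Y^{ss})$ by $y_\mu$. These are the refined Gysin classes that appear in \cite[Cor~1.1.9]{Web}.

\begin{lemma}\label{lem:strata}
We have $\nu[\cE_{A_\mu}]=(-1)^{\dim E^+}y_\mu$.
\end{lemma}
\begin{proof}
The stratum $\cE_{A_\mu}$ is given by $v\in V^+$ and $p|_{E^+}=0$. As elements of $H^*_T(V^{ss}\times E^\vee,\mathcal N)$, both $\nu[\cE_{A_\mu}]$ and $y_\mu$ are pushed forward from the locus $v\in V^+$. There $g$ is the pullback of the pairing $\pair{p}{e}$ on $E^+\oplus(E^+)^\vee$ along $(v,p)\mapsto(s(v),p|_{E^+})$. The two classes come from the Thom classes of $\{p=0\}$ and $\{e=0\}$, respectively. These Thom classes lie in
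\[
H_T^{2\dim E^+}\big(E^+\oplus(E^+)^\vee,\{\re\pair{p}{e}>0\}\big)\simeq\QQ,
\]
so they are proportional. Forgetting supports sends them to $\prod(-\epsilon_j)$ and $\prod\epsilon_j\neq0$, where the products run over the weights of $E^+$.
\end{proof}

\begin{corollary}\label{cor:ambient}
The space $\sH$ is spanned by algebraic classes. It is a module over the ring $H_{amb}\subset H^*(X)$ generated by Chern classes of representations, and it contains $H_{amb}$. In case (4b) we have $\sH=H_{amb}$.
\end{corollary}
\begin{proof}
If $e_A$ is interior then $A\supset A_\mu$ for some $\mu$, so $[\cE_A]$ is a product of characters times $[\cE_{A_\mu}]$. Hence $\sH$ is spanned by the classes $\pi_*(uy_\mu)$ with $u$ a polynomial in characters. Since $y_\zeta=1$, the first two assertions follow from \eqref{eq:borel} and the projection formula. In case (4b), if $V^+$ meets $V^{ss}$ then $E^+=E$. So $y_\mu$ is either zero or the product of the weights of $V/V^+$, and $\pi_*$ of a polynomial in characters lies in $H_{amb}$.
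\end{proof}

\section{Quasimaps with an orbifold base point}\label{sec:qmaps}
From now on $q$ lies in $\chi(G)\otimes\CC^*$. For interior $b$ define the $\sH$-valued series
\begin{equation}\label{eq:Ib}
I_b=\sum_{\delta\in\Lambda}(-1)^{\pair{\sigma}{\delta}}q^\delta\,\kappa(c^\circ_{b-\delta}).
\end{equation}
Let $S(z)$ be the quasimap operator recalled in \eqref{eq:Sq} below. The goal of this section is the following.

\begin{proposition}\label{prop:filtration}
For every interior $b$, the coefficients of $S(1)^{-1}I_b$ lie in $H^{\leq|b|-r-m}$.
\end{proposition}

For the small $I$-function and its derivatives, statements of this kind come from localization on graph spaces \cite{CK}. These series need not span the Hodge filtration. To reach every $b$ we allow the source curve to have an orbifold point that may also be a base point.

\subsection{Preliminaries}
A quasimap is a map $u:C\to[Y/G]$ that sends the nodes, the markings, and all but finitely many other points into $X$. The three-term complex $\mathcal T=[\mathfrak g\to V\to E]$ on $[Y/G]$, in degrees $-1,0,1$, is the tangent complex of the derived zero locus of $s$. It restricts to the tangent bundle on $X$, so $R\Gamma(C,u^*\mathcal T)$ has cohomology only in degrees $0$ and $1$. This gives moduli of quasimaps a perfect obstruction theory relative to moduli of curves. In case (4a) it is the one of \cite{CKM}. We record degrees in $\Hom(\chi(G),\QQ)$. All characters near $\theta$ have the same semistable locus and so have nonnegative degree on quasimaps. Hence only finitely many degrees with a given denominator occur below a given $\theta$-degree.

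With $Q_{0,2}(X,\beta)$ the space of $(0+)$-stable quasimaps, define
\begin{equation}\label{eq:Sq}
S(z)x=x+\sum_{\beta\neq0}q^\beta(ev_2)_*\Big(\frac{ev_1^*x}{z-\psi_2}\cap[Q_{0,2}(X,\beta)]^{\vir}\Big),
\end{equation}
and let $S^*(z)$ be its adjoint for the Poincar\'e pairing. By (3), $S(z)$ is homogeneous of degree $0$ when $\deg z=1$ and $\deg q=0$. In particular $S(1)-1$ raises degree.

\begin{lemma}\label{lem:wall}
There is a formal series $\tau'(q)$ with coefficients in $H^2(X)$ and no constant term such that $e^tS(1)x=\cS_{t+\tau'(q)}x$ for all $x\in\sH$.
\end{lemma}
\begin{proof}
In case (4a), Zhou's theorem \cite[Cor~1.11.3]{Zho} says that the genus zero $(0+)$-stable descendant potential at $\mathbf t(\psi)$ equals the Gromov--Witten potential at $\mathbf t(\psi)+[zI(z)-z]_+|_{z=-\psi}$, up to constant and linear terms in $\mathbf t$. Here $I(z)$ is the small $I$-function and $[\,\cdot\,]_+$ is the polynomial part. By homogeneity $[zI(z)-z]_+=(I_0-1)z+I_1$, with $I_0$ scalar and $I_1$ of degree $1$. Take the quadratic terms in $\mathbf t$ and apply the dilaton and divisor equations. This gives the lemma with $\tau'=I_1/I_0$.

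In case (4b), the same formula holds for the theory of $V\git G$ twisted by the equivariant Euler class of $E$ \cite[Sec~1.3]{GZZ} (for flag varieties this is in \cite{CK}). For a genus zero quasimap to $V\git G$ the bundle $u^*E$ is nonnegative on each component, so $H^1(C,u^*E(-x_2))=0$. By functoriality of virtual classes \cite{KiKP}, the twisted versions of \eqref{eq:S} and \eqref{eq:Sq} have nonequivariant limits, and restriction to $X$ intertwines these limits with \eqref{eq:S} and \eqref{eq:Sq} (compare \cite[Prop~2.4]{Iri11}). This gives the lemma on $H_{amb}$, which equals $\sH$ by Corollary \ref{cor:ambient}.
\end{proof}

\subsection{The moduli space}
Fix an interior $b$. Choose $\lambda\in\Lambda_\QQ$ satisfying \eqref{eq:interior}, so general that no $a_i$ and no root is integral on $\lambda$, and $w\lambda-\lambda\notin\Lambda$ for $1\neq w\in W$. Choose $\ell\geq1$ with $\ell\lambda\in\Lambda$. Then the centralizer of the homomorphism $\ell\lambda:\boldsymbol\mu_\ell\to G$ is $T$.

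Consider curves $C$ of the following kind. The \textit{main component} is the $\ell$-th root stack of a fixed $\PP^1$ at $0$, with chart $[\CC_x/\boldsymbol\mu_\ell]$. A possibly empty chain of rational curves is attached at $\infty$. There is one marking, which lies on the last component of the chain, or at $\infty$ if the chain is empty. Let $\cQ_\beta(\lambda)$ be the stack of quasimaps of degree $\beta$ from such curves for which
\begin{itemize}
\item each component of the chain has positive $\theta$-degree, and
\item the monodromy $\boldsymbol\mu_\ell\to G$ at $0$ is conjugate to $\ell\lambda$.
\end{itemize}
The point $0$ is not required to map into $X$. Scaling $x$ gives an action of $\CC^*$, and we normalize the equivariant parameter $z$ to be the weight of the coarse tangent line at $0$. Evaluation at the marking is an invariant map $ev:\cQ_\beta(\lambda)\to X$.

In the fiber of the universal $G$-bundle at $x=0$, the locus where $\boldsymbol\mu_\ell$ acts through $\ell\lambda$ is a $T$-torsor. So each $\chi\in M$ gives an equivariant line bundle $\mathcal L_\chi$ on $\cQ_\beta(\lambda)$.

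\begin{lemma}\label{lem:proper}
The stack $\cQ_\beta(\lambda)$ is a proper Deligne--Mumford stack.
\end{lemma}
\begin{proof}
We adapt \cite[Sec~4]{CKM}. The stack is open in a stack of maps from the universal curve over the smooth stack of our source curves, and its objects have finite automorphism groups. The length of the chain is bounded by the $\theta$-degree. A quasimap on the main component is determined by its pullback along the $\ell$-fold cyclic cover by $\PP^1$, and ordinary quasimaps of fixed degree are bounded \cite[Thm~3.2.5]{CKM}. So the stack has finite type.

For $c$ divisible by $\ell$ and sufficiently divisible, the semi-invariants of weight $c\theta$ cut out the unstable locus and embed $X$ in a projective space $\PP$. They send our quasimaps to stable quasimaps from the coarse curves to $\PP$. The latter form a proper stack, namely the locus in the one-pointed graph space of $\PP$ where the marking lies over $\infty$.

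Given a family over the generic point of a discrete valuation ring, we thus get, after base change, a unique limit curve and a unique limit quasimap to $\PP$. Away from its base locus this is a map to $X$. Together with the generic fiber it defines a map to $[Y/G]$ on the complement of finitely many smooth points of the special fiber. A torsor under a reductive group extends uniquely over a closed point of a regular surface \cite[Thm~6.13]{CTS}, and the equivariant map to the affine scheme $Y$ then extends by Hartogs' theorem. At $0$ we apply this on the chart $\CC_x$, where uniqueness makes the extension $\boldsymbol\mu_\ell$-equivariant. The conjugacy class of the monodromy is locally constant. This verifies the valuative criteria.
\end{proof}

\subsection{Proof of Proposition \ref{prop:filtration}}
We first describe the fixed loci with empty chain. A fixed quasimap is constant away from $0$. Since $X$ has no stabilizers, its restriction to $\CC_x$ has a unique $\CC^*$-equivariant structure, and this structure restricts to the given one for $\boldsymbol\mu_\ell$. The stack of maps $[\CC_x/\CC^*]\to[Y/G]$ is the disjoint union, over conjugacy classes of cocharacters, of the attracting loci in $Y$ modulo the associated parabolic subgroups \cite[Thm~1.4.8]{HL}; compare \cite[Prop~4.0.1]{Web}.

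By our choice of $\lambda$, a conjugacy class with the right monodromy contains exactly one cocharacter $\ell\mu$ with $\mu=\lambda+\delta$ and $\delta\in\Lambda$. Its parabolic is the Borel subgroup $B_\mu$ whose roots are positive on $\mu$. So the fixed loci with empty chain are the projective schemes
\[
F_\mu=(Y^{ss}\cap V^+)/B_\mu\subset Y^{ss}/B_\mu,\qquad\mu\in\lambda+\Lambda,
\]
where the point $v$ corresponds to the quasimap $x\mapsto(\ell\mu)(x)\cdot v$.

Over $F_\mu$ each term of $u^*\mathcal T$ is filtered by line bundles, one for each weight $\chi$, of degree $\pair{\chi}{\mu}$. The cohomology of such a line bundle has Chern roots $\chi+jz$, with $j\in\ZZ$ in the range $0\leq j\leq\pair{\chi}{\mu}$ for $H^0$ and $\pair{\chi}{\mu}<j<0$ for $H^1$. Also
\begin{equation}\label{eq:Lchi}
c_1(\mathcal L_\chi)|_{F_\mu}=\chi+\pair{\chi}{\mu}z.
\end{equation}
The fixed part of the virtual tangent bundle is therefore $V^+-E^+-\mathrm{Lie}\,B_\mu$. The virtual class of a projective scheme depends only on the scheme and on this K-theory class \cite[Thm~4.6]{Sie}, so $[F_\mu]^{\vir}$ pushes forward to $y_\mu$ in $H^*(Y^{ss}/B_\mu)$. Writing $[\chi]=\lfloor\pair{\chi}{\mu}\rfloor$, the localization residue of $F_\mu$, pushed forward to $X$ and evaluated at $z=1$, is
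\begin{equation}\label{eq:residue}
\pi_*^{B_\mu}\left(y_\mu\,\frac{\prod_iR^\circ_{[\xi_i]}(\xi_i)}{\prod_jR^\circ_{[\epsilon_j]}(\epsilon_j)\;\prod_{\alpha>0}R^\circ_{[\alpha]}(\alpha)R^\circ_{[-\alpha]}(-\alpha)}\right).
\end{equation}

For each character in this formula we have $[-\chi]=-[\chi]-1$, and so
\[
R^\circ_{[\chi]}(\chi)\,R^\circ_{[-\chi]}(-\chi)=\begin{cases}(-1)^{[\chi]}&\pair{\chi}{\mu}>0\\(-1)^{[\chi]+1}&\pair{\chi}{\mu}<0.\end{cases}
\]
Lemma \ref{lem:strata} and \eqref{eq:borel} supply one more sign for each $\epsilon_j$ and each $\alpha>0$ that is positive on $\mu$. Hence every $\epsilon_j$ and every $\alpha>0$ contributes $(-1)^{[\chi]+1}$ in total. Put $b_i^0=-\lfloor\pair{a_i}{\lambda}\rfloor$, so that $[a_i]=-(b^0-\delta)_i$ and $A_\mu=A(b^0-\delta)$. We conclude that \eqref{eq:residue} equals
\[
(-1)^{\pair{\sigma}{\delta}}\,\kappa(c^\circ_{b^0-\delta})
\]
up to a sign independent of $\delta$. Before setting $z=1$, the residue is homogeneous of degree $|b^0|-r-m$.

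By \eqref{eq:interior} we have $b_i\geq b_i^0$. Insert the equivariant class
\[
\Xi=\prod_i\;\prod_{b_i^0\leq j<b_i}\big((j+\pair{a_i}{\lambda})z-c_1(\mathcal L_{a_i})\big).
\]
By \eqref{eq:Lchi} and \eqref{eq:rec}, this replaces $c^\circ_{b^0-\delta}$ by $c^\circ_{b-\delta}$. So the loci $F_\mu$, weighted by $q^{\mu-\lambda}$, together contribute $\pm I_b(z)$, where $I_b(z)$ is homogeneous of degree $|b|-r-m$ and $I_b(1)=I_b$.

The remaining fixed loci are $F_\mu\times_XQ_{0,2}(X,\beta')$, where the second factor parametrizes the chain. By the normalization sequence their virtual classes are the Gysin pullbacks of the product classes, and their virtual normal bundles have one additional factor $-z-\psi$ from smoothing the node at $\infty$. The virtual localization formula \cite{GP} now gives
\[
\sum_\beta q^{\beta-\lambda}\,ev_*\big(\Xi\cap[\cQ_\beta(\lambda)]^{\vir}\big)=\pm S^*(-z)\,I_b(z).
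\]
By Lemma \ref{lem:proper} the left side has coefficients in $H^*(X)[z]$. They are homogeneous of degree $|b|-r-m$, so at $z=1$ they lie in $H^{\leq|b|-r-m}$.

Finally $S^*(-z)=S(z)^{-1}$, as in \cite[Prop~5.3.1]{CK}. Indeed, the same localization with a second marked chain in place of the orbifold point shows that $S^*(-z)S(z)$ is polynomial in $z$, and it has the form $1+O(1/z)$. This proves the proposition.\qed

\section{Mirror symmetry}

\subsection{The comparison map}
Let $U$ be the set of $q\in\chi(G)\otimes\CC^*$ for which $\hat q$ is nondegenerate. It is Zariski open and contains $\exp\cD_G$ by Lemma \ref{lem:nondeg}. Let $\VV'$ be the variation of weight $D$ on $U$ with fibers $\VV_{\hat q}(r+m)$. Thus $\VV'_\QQ=(2\pi\ii)^{r+m}\VV_\QQ$, and by Lemma \ref{lem:hodge}
\begin{equation}\label{eq:Fp}
F^p\VV'\text{ is spanned by the }\omega_b\text{ with }b\text{ interior and }|b|-r-m\leq D-p.
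\end{equation}
For $t\in\cD_G$ define $\Phi:\VV'_\CC\to\sH_\CC$ by
\begin{equation}\label{eq:Phi}
\Phi(\omega_b)=\kappa\big(e^{-\pi\ii\sigma}\,\Psi^\circ_b(t+\pi\ii\sigma)\big)=e^tI_b\qquad(b\text{ interior}).
\end{equation}
This is well defined. If a combination of the $\omega_b$ vanishes in $\VV$, then by Lemma \ref{lem:series}(iii) the same combination of the $\Psi^\circ_b$ dies in $H^*(\cE)$, and so $\nu$ kills it by Proposition \ref{prop:radical}. The map $\Phi$ is flat by Lemma \ref{lem:series}(i).

\begin{lemma}\label{lem:F}
For large $L$, the series $\tau'$ converges on $\cD_G$, the operator $\cS_{\tau(t)}$ preserves $\sH_\CC$ and converges there, and $\Phi(F^p\VV')=F^p_{\tau(t)}\cap\sH_\CC$ for all $p$. In particular $\Phi$ is surjective.
\end{lemma}
\begin{proof}
Choose a basis of $\sH$ consisting of classes $\kappa(c^\circ_{e_A})$ with $e_A$ interior. Such a class is homogeneous of degree $|A|-r-m$. Let $\mathbf I$ be the endomorphism of $\sH_\CC$ sending each of them to $I_{e_A}$. By Lemma \ref{lem:series}(ii), $\mathbf I$ is a convergent series with constant term $1$, and it is uniformly close to $1$ on $\cD_G$ for large $L$. Hence it has a convergent Gauss factorization $\mathbf I=\mathbf S\mathbf P$, in which $\mathbf S-1$ raises degree and $\mathbf P^{\pm1}$ preserve each $\sH_\CC\cap H^{\leq j}$.

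By Proposition \ref{prop:filtration} the map $S(1)^{-1}\mathbf I$ does not raise degree, so neither does $S(1)^{-1}\mathbf S$. But $S(1)^{-1}\mathbf S$ differs from the inclusion $\sH\subset H^*(X)$ by a map that raises degree. Hence $S(1)|_{\sH}=\mathbf S$. By Lemma \ref{lem:wall} we get $\cS_{\tau(t)}|_{\sH}=e^t\mathbf S$, and $\tau'$ is the degree $1$ part of $\mathbf S1$.

Proposition \ref{prop:filtration} and \eqref{eq:Fp} now give $\Phi(F^p\VV')\subset e^t\mathbf S(\sH_\CC\cap H^{\leq D-p})$. The right side equals $e^t\mathbf I(\sH_\CC\cap H^{\leq D-p})$, which is spanned by images of forms $\omega_{e_A}\in F^p\VV'$. So equality holds.
\end{proof}

\begin{lemma}\label{lem:Q}
We have $\Phi(\VV'_\QQ)=(2\pi\ii)^{-D}\,\Gam_X\,\Theta\sH$.
\end{lemma}
\begin{proof}
The tangent bundle of $X$ has class $V-E-\mathfrak g$. So in $H^*_T(Y^{ss},\CC)$ the ratio $\Gam_\cE/\Gam_X$ is the product of $\Gamma(1+\chi)\Gamma(1-\chi)$ over the $\epsilon_j$ and the positive roots. By \eqref{eq:reflect},
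\[
\Gam_X^{-1}e^{-\pi\ii\sigma}=\Theta(u_0)\,\Gam_\cE^{-1}
\]
for a power series $u_0$ in characters with rational coefficients. Let $f\in\Hom(\sH,\QQ)$. By Poincar\'e duality there is $u\in H^*(\cE,\QQ)$ with $f(\kappa(u_0x))=\int_\cE ux$ for all $x\in H_c^*(\cE)$. Since $\kappa$ lowers degree by $r+m$, Proposition \ref{prop:periods} gives a rational class $\gamma$ with
\[
f\big(\Theta^{-1}\Gam_X^{-1}\Phi(\omega_b)\big)=(2\pi\ii)^{r+m-d}\int_\cE\Theta(u)\,\Gam_\cE^{-1}\,\Psi_b^\circ=(2\pi\ii)^{r+m-d}\int_\gamma\omega_b.
\]
The $\omega_b$ span $\LL_\CC$, and $\LL_\QQ$ surjects onto $\VV_\QQ$. So $f\circ\Theta^{-1}\Gam_X^{-1}\Phi$ takes values in $(2\pi\ii)^{2r+2m-d}\QQ=(2\pi\ii)^{-D}\QQ$ on $\VV'_\QQ$. This proves one inclusion, and equality follows because $\Phi$ is surjective.
\end{proof}

\subsection{Proofs of the main results}
We use two facts about a polarizable rational variation of Hodge structure with a lattice on a smooth connected quasi-projective variety; see \cite[Prop~7.5]{Del72}, \cite{And}, and \cite[Ch~III]{GGK}.
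\begin{enumerate}
\item[(a)] At a very general point, the Mumford--Tate group contains a subgroup of finite index in the monodromy group.
\item[(b)] The identity component $\mathbf M$ of the Zariski closure of the monodromy group is normal in this Mumford--Tate group, and the period map on the universal cover takes values in a single $\mathbf M(\RR)$-orbit.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $F^p=F^p_{\tau(t)}\cap\sH_\CC$, and let a bar denote conjugation for the rational structure \eqref{eq:A}. Lemmas \ref{lem:F} and \ref{lem:Q} and the purity of $\VV'$ give $F^p+\overline F^{D+1-p}=\sH_\CC$.

We show that this sum is direct at $t=-y\theta$ for $y\gg0$. The operator $y^{-\deg}\Gam_X^{-1}$ carries the real structure to $(2\pi\ii)^{-D}\Theta\sH_\RR$. It carries $F^p$ to a subspace converging to $e^{-\theta}(\sH_\CC\cap H^{\leq D-p})$ as $y\to\infty$. So it suffices to know that
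\[
e^{-\theta}H^{\leq D-p}\cap e^{\theta}H^{\leq p-1}=0,
\]
and this follows from the hard Lefschetz theorem for the ample class $\theta$. Hence, for $t$ in a nonempty open subset of $\cD_G$, the A-model on $\sH_\CC$ is a pure Hodge structure of weight $D$ and $\Phi$ is a morphism of Hodge structures.

The identity $S^*(-z)S(z)=1$ gives $Q(F^p,F^{D+1-p})=0$. Hodge symmetry shows that the parts of $\sH$ of degrees $j$ and $D-j$ have equal dimension, so hard Lefschetz holds within $\sH$. Since $\sH$ consists of algebraic classes, the Hodge--Riemann relations on $X$ show that $\pm Q$ polarizes the limiting structure above, and hence the structure at $-y\theta$ for $y\gg0$.

By Lemma \ref{lem:Q}, the kernel $K$ of $\Phi$ is a flat rational subspace of $\VV'$ over $\cD_G$. Our open set contains a very general point. There $K$ is a Hodge substructure and $\Phi^*Q$ is a Hodge tensor. By (a), a subgroup of finite index in the monodromy group preserves $K$ and preserves $\Phi^*Q$ up to scalars. These scalars are $\pm1$ because the monodromy preserves a lattice. So $K$ and $\Phi^*Q$ extend over a connected finite \'etale cover $\widetilde U\to U$.

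The orthogonal projector onto $K$ for a polarization of $\VV'$, and the form $\Phi^*Q$, are flat tensors that are Hodge on an open set. They are therefore Hodge everywhere. Thus $\bA=\VV'/K$ is a direct summand of $\VV'$ on $\widetilde U$. The form $\pm Q$ on $\bA$ is flat, nondegenerate, Hodge, and a polarization at one point, so it is a polarization everywhere. By Lemma \ref{lem:hodge}, $\bA$ is a direct summand of $H^{d-2}(\overline Z_{\hat q})(r+m-1)$. By Lemmas \ref{lem:F} and \ref{lem:Q}, $\Phi$ identifies its pullback with the A-model over all of $\cD_G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gamma}]
The vector $b=e_{n+1}+\dots+e_N=e_{A_\zeta}$ is interior. By \eqref{eq:omega} and \eqref{eq:Fp} the form $\omega$ lies in $F^D\VV'$, so $\Phi(\omega)$ is a scalar multiple of $J(\tau(t))$. Explicitly,
\[
\Phi(\omega)=e^t\sum_{\delta\in\Lambda}(-1)^{\pair{\sigma}{\delta}}q^\delta\,\kappa\Big(c^\circ_{b-\delta}\prod_{\alpha>0}(\alpha+\pair{\alpha}{\delta})\Big).
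\]
The constant term of the sum is $|W|$, by Lemma \ref{lem:series}(ii), Lemma \ref{lem:strata}, and \eqref{eq:borel}. So the scalar is nowhere zero on $\cD_G$ for large $L$.

The functional $Q(\,\cdot\,,(2\pi\ii)^{-D}\Gam_X\Theta(\ch\mathcal F))$ is rational on the A-model and sends $J$ to $(2\pi\ii)^D\mathsf Z_{\mathcal F}$. By Lemma \ref{lem:Q}, its composition with $\Phi$ is $(2\pi\ii)^{-r-m}$ times a flat rational functional on $\VV$. Extend the latter to $H^{d-1}(\TT_{\hat q}\setminus Z_{\hat q},\QQ)$ to get $\gamma_{\mathcal F}$. The corollary follows because $\mathsf Z_{\mathcal O_{pt}}=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
Suppose all genus zero invariants of nonzero degree vanish. Then $\cS_\tau=e^\tau$, so $F^D$ is spanned by $e^{\tau(t)}$. Let $O\subset\PP(\sH_\CC)$ be the Zariski closure of the set of these lines for $t\in\cD_G$. The set $\exp H^2(X,\CC)$ is Zariski closed among classes with constant term $1$. So every point of $O$ with nonzero constant term is represented by $e^x$ for some $x\in H^2(X,\CC)$.

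Apply (b) to $\bA$. The $\mathbf M(\CC)$-orbit of the Hodge flag is complete, because $\mathbf M$ is normal in the Mumford--Tate group, in which the stabilizer of the flag is parabolic. So the $\mathbf M(\CC)$-orbit of the line $F^D$ is closed, and it contains $O$. By analytic continuation $O$ is also the Zariski closure of the lines $F^D$ over the whole universal cover of $\widetilde U$, so it is stable under monodromy. Hence $O$ is a single $\mathbf M(\CC)$-orbit.

As $y\to\infty$, the line spanned by $e^{\tau(-y\theta)}$ tends to the line $H^{2D}(X,\CC)$, which is real. Since $\mathbf M$ is defined over $\QQ$, it follows that $O$ is stable under conjugation. For the rational structure \eqref{eq:A}, the conjugate of $e^\tau$ is $\pm(\Gam_X/\Gam_X^\vee)e^{x}$ for some $x\in H^2(X,\CC)$. Therefore
\[
\log(\Gam_X/\Gam_X^\vee)=-2\sum_{j\geq3\text{ odd}}\zeta(j)\,(j-1)!\,\ch_j(T_X)
\]
lies in $H^2(X,\CC)$, where $\zeta(j)$ is the Riemann zeta value. So $\ch_j(T_X)=0$ for all odd $j$, and all odd Chern classes vanish rationally.
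\end{proof}

\end{document}
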